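\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\orig}{\mathbf 0}
\newcommand{\tlam}{\tau_\lambda}
\newcommand{\ut}{\underline\tau}
\newcommand{\nm}[2]{\|#1\|_{(#2)}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The Triangle Condition and the Infra-Red Bound\\
for the Random Connection Model in Explicit Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Poisson random connection model on $\Rd$ with an arbitrary symmetric and integrable connection function. We prove the triangle condition in every dimension $d\ge15$ and the infra-red bound in every dimension $d\ge19$, with explicit constants. This includes the Boolean model, for which both statements were known only above an unspecified dimension. We also prove the triangle condition in every dimension $d>6$ for connection functions bounded by $5\cdot10^{-6}$. The triangle is controlled by combining two differential inequalities with the sharp form of Young's convolution inequality. The lace expansion is used only afterwards, for the infra-red bound.
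\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{The random connection model}
A \emph{connection function} is a measurable map $\varphi\colon\Rd\to[0,1]$ with
\begin{equation}\label{eq:phi}
\varphi(x)=\varphi(-x),\qquad 0<q_\varphi:=\int\varphi(x)\dd x<\infty .
\end{equation}
The random connection model (RCM) is the graph $\xi$ whose vertices are the points of a Poisson process of intensity $\lambda$ on $\Rd$, each pair $x,y$ being joined independently with probability $\varphi(x-y)$. The indicator function of a ball gives the Boolean model. We write $\xi^{x_1,\dots,x_m}$ for the graph with additional vertices at $x_1,\dots,x_m$.

The two-point function $\tlam(x)$ is the probability that $\orig$ and $x$ are connected in $\xi^{\orig,x}$. The critical intensity $\lambda_c$ is the infimum of those $\lambda$ for which the cluster of $\orig$ in $\xi^\orig$ is infinite with positive probability. The expected size of this cluster is
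\[
\chi(\lambda)=1+\lambda\widehat\tau_\lambda(\orig),\qquad\text{where } \widehat f(k)=\int \e^{\mathrm ik\cdot x}f(x)\dd x .
\]
It is finite for $\lambda<\lambda_c$, see \cite{Mee,CD}. With $\star$ denoting convolution, the \emph{triangle} is
\[
\triangle_\lambda:=\lambda^2\sup_{x\in\Rd}\tlam^{\star3}(x),
\]
and the \emph{triangle condition} is the statement $\triangle_{\lambda_c}<\infty$.

\subsection{Main results}
Heydenreich, van der Hofstad, Last and Matzke \cite[Theorem 1.2]{HHLM} proved the triangle condition and an infra-red bound for $d\ge d^*$, under three hypotheses (H1.1)--(H1.3) on the variance, the convolution powers and the Fourier transform of $\varphi$. Their proof provides no value for $d^*$. We give explicit dimensions and assume only \eqref{eq:phi}. Throughout,
\[
\beta:=(3/4)^{d/2}.
\]

\begin{theorem}[Triangle condition and infra-red bound]\label{thm:main}
Let $\varphi$ be any connection function on $\Rd$.
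\begin{enumerate}
\item If $d\ge15$, then $\triangle_\lambda\le\min\{0.16,3\beta\}$ for all $\lambda\in[0,\lambda_c]$.
\item If $d\ge19$, then for all $\lambda\in[0,\lambda_c]$,
\begin{equation}\label{eq:IR}
\lambda|\widehat\tau_\lambda(k)|\le\frac{|\widehat\varphi(k)|+120\,q_\varphi\beta}{\widehat\varphi(\orig)-\widehat\varphi(k)}\qquad(k\ne\orig).
\end{equation}
For $\lambda=\lambda_c$, the function $\tlam$ belongs to $L^{3/2}$ and \eqref{eq:IR} holds for almost every $k$.
\item If $d\ge7$ and $\|\varphi\|_\infty\le5\cdot10^{-6}$, then $\triangle_\lambda\le71\|\varphi\|_\infty$ for all $\lambda\in[0,\lambda_c]$.
\end{enumerate}
\end{theorem}

Part 3 covers the spread-out model $\varphi_L(x)=L^{-d}h(x/L)$ for every connection function $h$, every $d>6$ and every $L\ge6$.

\begin{theorem}[The critical point and $\gamma=1$]\label{thm:gamma}
Under the assumptions of part 1 or part 3 of Theorem~\ref{thm:main}, we have $1\le\lambda_cq_\varphi\le1.083$ and
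\[
\frac{\lambda}{\lambda_c-\lambda}\le\chi(\lambda)-1\le\frac{1.17\,\lambda}{\lambda_c-\lambda}\qquad(\lambda<\lambda_c).
\]
\end{theorem}

The conjectured range for the triangle condition and the infra-red bound is $d>6$, and we do not reach it. For the Boolean model, the former remains open for $7\le d\le14$ and the latter for $7\le d\le18$.

\subsection{Literature overview and discussion}
The triangle condition and the two differential inequalities on which we rely originate with Aizenman and Newman \cite{AN}. Hara and Slade \cite{HS} verified the condition for bond percolation on $\mathbb Z^d$ in high dimensions by means of the lace expansion. The computer-assisted proof of Fitzner and van der Hofstad \cite{FH} applies for $d\ge11$. Blanc-Renaudie \cite{BR} reduced mean-field behavior on the lattice, in any $d>6$ where it holds, to a finite computation.

In the continuum, the closest work is \cite{HHLM}. Dickson and Heydenreich extended it to marked models \cite{DH1} and expanded $\lambda_c$ as $d\to\infty$ \cite{DH2}. Dickson and Liu \cite{DL} determined the decay of $\tau_{\lambda_c}$. These results need $d$ to be sufficiently large, and we know of no earlier explicit dimension for the Boolean model. Caicedo and Dickson \cite{CD} derived further critical exponents from a small triangle. Long-range models can be mean-field also for $d\le6$, see \cite{HHLM} and, on the lattice, Hutchcroft \cite{Hut}. We do not consider that regime.

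Proofs of mean-field behavior that avoid the lace expansion were given for sufficiently spread-out lattice percolation by Duminil-Copin and Panis \cite{DP} and by Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. Like \cite{DMPS}, we start from upper and lower bounds on the derivative of the two-point function and tolerate a loss in the exponents. Where they use random walk estimates, we use Young's inequality.

\subsection{Overview, discussion of proof, and notation}
On $\Rd$, the best constant in Young's inequality is exponentially small in $d$ \cite{Bec,BL}. Together with H\"older's inequality, it shows that convolving any function with itself spreads it out by a definite amount. This is the mechanism behind the entropy power inequalities in \cite{Lie,BC}. Now $\partial_\lambda\tlam\le\tlam\star\tlam$, and the two sides have nearly the same integral while the triangle is small. We deduce that, for $p>1$, the $L^p$ norm of $\tlam$ grows like a smaller power of the $L^1$ norm. This in turn bounds the triangle.

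Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:boot} contains the bootstrap just described. In Section~\ref{sec:lace} we insert the resulting $L^p$ bounds into the lace expansion of \cite{HHLM}. The theorems are proved in Section~\ref{sec:proof}. Appendix~\ref{sec:app} bounds the convolution powers of $\varphi$. Every numerical inequality below is the evaluation of an explicit finite expression.

A dilation of space leaves $\lambda q_\varphi$, $\|\varphi\|_\infty$ and the statements of both theorems unchanged \cite[Section 5.1]{HHLM}. So \emph{we assume from now on that $q_\varphi=1$}. We write $\|\cdot\|_p$ for the $L^p$ norm and
\[
\nm f\theta:=\|f\|_{1/(1-\theta)}\qquad(0\le\theta\le1).
\]
For $\lambda<\lambda_c$ we put
\[
S(\lambda):=\int\tlam(x)\dd x,\qquad T(\lambda):=\tlam^{\star3}(\orig),\qquad Z(\lambda):=\lambda+\frac1{S(\lambda)} .
\]
Until Section~\ref{sec:proof}, all intensities are smaller than $\lambda_c$. Inequalities involving $\lambda$-derivatives are meant almost everywhere. Results of \cite{HHLM} are numbered as in its revised version.

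\section{Preliminaries}\label{sec:prelim}

\subsection{Differential inequalities}
The results quoted in this subsection hold for every connection function. By \cite[Lemma 2.2]{HHLM}, we have $\tlam=\varphi+\int_0^\lambda v_t\dd t$, where
\[
v_t(x)=\int\mathbb P_t\big(\orig\text{ and }x\text{ are connected in }\xi^{\orig,y,x}\text{ but not in }\xi^{\orig,x}\big)\dd y .
\]
On this event the edge $\{\orig,x\}$ is absent, and there are disjoint connections from $y$ to $\orig$ and from $y$ to $x$. The latter are independent of that edge. The BK inequality \cite[Theorem 2.1]{HHLM} therefore gives
\begin{equation}\label{eq:upper}
0\le v_t\le(1-\varphi)\,\tau_t^{\star2}.
\end{equation}
In particular, $S$ is locally Lipschitz, $S(0)=1$ and $S'=\int v_\lambda\le S^2$. The functions $T$ and $Z$ are continuous and non-decreasing.

In the other direction, \cite[Lemma 6.2 and the identity preceding it]{HHLM} give $S'\ge S^2-T\chi^2$. Since $\chi=SZ$, this reads
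\begin{equation}\label{eq:lower}
S'\ge(1-TZ^2)S^2 .
\end{equation}
Equivalently $Z'\le TZ^2$, and $Z(0)=1$ yields
\begin{equation}\label{eq:Z}
\frac1{Z(\lambda)}\ge1-\int_0^\lambda T(t)\dd t .
\end{equation}
For $\mu\ge1$, call $\Lambda<\lambda_c$ \emph{$\mu$-good} if $S^2\le\mu S'$ on $[0,\Lambda]$. By \eqref{eq:lower}, this is the case if $T(\Lambda)Z(\Lambda)^2\le1-1/\mu$. For $\mu$-good $\Lambda$, integrating $(1/S)'\le-1/\mu$ gives
\begin{equation}\label{eq:S}
S(t)\le\frac\mu{\Lambda-t}\qquad(0\le t<\Lambda).
\end{equation}
Finally, \eqref{eq:upper} implies $\tlam^{\star j}\le\varphi^{\star j}+j\int_0^\lambda\tau_t^{\star(j+1)}\dd t$. By iteration, for $m>j\ge1$,
\begin{equation}\label{eq:taylor}
\tlam^{\star j}\le\sum_{n=j}^{m-1}\binom{n-1}{j-1}\lambda^{n-j}\varphi^{\star n}
+(m-j)\binom{m-1}{j-1}\int_0^\lambda(\lambda-t)^{m-j-1}\tau_t^{\star m}\dd t .
\end{equation}

\subsection{Convolution inequalities}
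Let $K(\theta):=\big(\theta^\theta/(1-\theta)^{1-\theta}\big)^{d/2}$, with $K(0)=K(1)=1$. The sharp Young inequality \cite{Bec,BL} states that, if $\theta_i\ge0$ and $\theta=\theta_1+\dots+\theta_n\le1$, then
\begin{equation}\label{eq:young}
\nm{f_1\star\dots\star f_n}\theta\le\frac{K(\theta_1)\cdots K(\theta_n)}{K(\theta)}\prod_{i=1}^n\nm{f_i}{\theta_i}.
\end{equation}
The constant is the $d$-th power of a number in $(0,1]$. Hence \emph{an upper bound on it in one dimension holds in all higher dimensions}. We shall use the special cases
\begin{equation}\label{eq:young3}
\|f\star g\|_3\le\beta\|f\|_{3/2}\|g\|_{3/2},\qquad
\|f\star g\star h\|_\infty\le\beta\|f\|_{3/2}\|g\|_{3/2}\|h\|_{3/2}.
\end{equation}
H\"older's inequality takes the form
\begin{equation}\label{eq:holder}
\nm f{\sigma\theta}\le\|f\|_1^{1-\sigma}\nm f\theta^\sigma\qquad(0\le\sigma\le1).
\end{equation}
In particular $\nm\varphi\theta\le\|\varphi\|_\infty^\theta\le1$. For the convolution powers of $\varphi$ we need bounds that are better than \eqref{eq:young} by a constant factor. They are proved in Appendix~\ref{sec:app}.

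\begin{prop}[Convolution powers of the connection function]\label{prop:ball}
Let $d\ge15$ and $b_n:=\|\varphi^{\star n}\|_\infty$.
\begin{enumerate}
\item[(a)] We have $b_3\le0.052$, and $b_3\le0.0268$ if $d\ge19$.
\item[(b)] We have $b_n\le C_n\big(\e/(n+0.42)\big)^{d/2}$ for $n\ge4$, where $C_4=0.4$ and $C_n=0.372$ for $n\ge5$.
\item[(c)] We have $b_4\le0.0084$.
\end{enumerate}
\end{prop}

\section{Bootstrap analysis}\label{sec:boot}

\subsection{Growth of the norms of the two-point function}
The next lemma is the central step. We interpolate the norms of the derivative $v_\lambda$, whose mass is exactly $S'$, before we replace it by the upper bound $\tlam^{\star2}$, whose mass is larger. This keeps the loss caused by $\mu>1$ small.

\begin{lemma}[Growth of $L^p$ norms]\label{lem:growth}
Let $0<\theta<1/3$, $1/3<a<1$ and $c\ge a$. Put
\[
\kappa_0=\frac{K(3\theta/2)^2}{K(3\theta)},\qquad\kappa_1=\frac{K(\theta)K(2\theta)}{K(3\theta)},
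\]
and assume that
\begin{equation}\label{eq:cond}
\mu\kappa_0<c^3,\qquad2\mu\kappa_1\le a(3a-1).
\end{equation}
If $\Lambda$ is $\mu$-good, then for $\lambda\le\Lambda$ and $0\le\sigma\le1$,
\[
\nm\tlam{\sigma\theta}\le\max\{1,c^\sigma/a_\sigma\}\,S(\lambda)^{a_\sigma},\qquad\text{where }a_\sigma:=1-\sigma(1-a).
\]
\end{lemma}

\begin{proof}
The function $Y(\lambda)=\nm{\tlam^{\star2}}{3\theta}$ is continuous. We claim that on $[0,\Lambda]$,
\begin{equation}\label{eq:claim}
\mu Y<c^3S^{3a-1}.
\end{equation}
This holds at $0$, because $Y(0)\le\kappa_0$ by \eqref{eq:young}. Suppose it holds on $[0,\lambda)$, where $\lambda\le\Lambda$. For $t<\lambda$, \eqref{eq:upper} and $S^2\le\mu S'$ give $\nm{v_t}{3\theta}\le(cS^{a-1})^3S'$. As $\|v_t\|_1=S'$, \eqref{eq:holder} implies
\begin{equation}\label{eq:v}
\nm{v_t}{\sigma\theta}\le\big(cS(t)^{a-1}\big)^\sigma S'(t)\qquad(0\le\sigma\le3).
\end{equation}
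Integrating, we obtain for $t\le\lambda$ and $\sigma\le1$ that
\begin{equation}\label{eq:tau}
\nm{\tau_t}{\sigma\theta}\le1+\frac{c^\sigma}{a_\sigma}\big(S(t)^{a_\sigma}-1\big)\le\max\{1,c^\sigma/a_\sigma\}\,S(t)^{a_\sigma}.
\end{equation}
Next, $\tlam^{\star2}=\varphi^{\star2}+2\int_0^\lambda v_t\star\tau_t\dd t$. We apply \eqref{eq:young}, then \eqref{eq:v} with $\sigma=2$ and \eqref{eq:tau} with $\sigma=1$, and get
\[
Y(\lambda)\le\kappa_0+\frac{2\kappa_1c^3}a\int_0^\lambda S^{3a-2}S'\dd t
=\kappa_0+\frac{2\kappa_1c^3}{a(3a-1)}\big(S(\lambda)^{3a-1}-1\big).
\]
By \eqref{eq:cond}, the claim holds at $\lambda$. So \eqref{eq:claim} has no first point of failure, and \eqref{eq:tau} holds on $[0,\Lambda]$.
\end{proof}

We use two sets of parameters. In both, \eqref{eq:cond} follows from the listed bounds on $\kappa_0$ and $\kappa_1$.
\[
\begin{array}{c|cccc|cc}
&\mu&\theta&a&c&\kappa_0\le&\kappa_1\le\\\hline
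d\ge15&1.17&1/18&0.8&0.805&0.4452&0.475\\
d\ge19&1.05&1/30&0.815&0.824&0.531&0.559
\end{array}
\]
In the first row take $\sigma=3/4$ and note that $0.805^3<0.85^4$. In the second take $\sigma=1$. We find
\begin{align}
\nm\tlam{1/24}^{24}&\le S(\lambda)^{20.4}&&\text{if $d\ge15$ and $\lambda$ is $1.17$-good},\label{eq:g15}\\
\nm\tlam{1/30}^{10}&\le1.12\,S(\lambda)^{8.15}&&\text{if $d\ge19$ and $\lambda$ is $1.05$-good}.\label{eq:g19}
\end{align}

\subsection{The bootstrap argument in high dimensions}

\begin{prop}[The forbidden region for $d\ge15$]\label{prop:15}
Let $d\ge15$. Every $\lambda<\lambda_c$ is $1.17$-good and satisfies $\lambda\le1.083$ and $\triangle_\lambda\le\min\{0.16,3\beta\}$. If $d\ge19$, then every $\lambda<\lambda_c$ is $1.05$-good and satisfies $\lambda\le1.04$.
\end{prop}

\begin{proof}
We have $Z(0)=1$ and $T(0)\le0.052$. We show for $\Lambda<\lambda_c$ that
\begin{equation}\label{eq:forbid}
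Z(\Lambda)\le1.085,\ \ T(\Lambda)\le0.123\qquad\Longrightarrow\qquad Z(\Lambda)\le1.083,\ \ T(\Lambda)\le0.121 .
\end{equation}
By continuity, the right-hand side then holds on all of $[0,\lambda_c)$.

Assume the left-hand side. Then $\Lambda\le1.085$, and $\Lambda$ is $1.17$-good since $0.123\cdot1.085^2<1-1/1.17$. For $\lambda\le\Lambda$, \eqref{eq:taylor} with $m=24$ and Proposition~\ref{prop:ball} give
\begin{equation}\label{eq:sup}
\|\tlam^{\star3}\|_\infty\le b_3+3b_4\lambda+p(\lambda)+R(\lambda),
\end{equation}
where
\[
p(\lambda)=0.372\sum_{n=5}^{23}\binom{n-1}2\Big(\frac\e{n+0.42}\Big)^{d/2}\lambda^{n-3},\qquad
R(\lambda)=5313\int_0^\lambda(\lambda-t)^{20}\|\tau_t^{\star24}\|_\infty\dd t .
\]
At the origin we gain from the factor $1-\varphi$ in \eqref{eq:upper}. By Jensen's inequality, $\int\varphi\,(\tau_t^{\star2})^2\ge T(0)^2$. Hence
\[
T(\lambda)=T(0)+3\int_0^\lambda\!\!\int v_t\,\tau_t^{\star2}\dd x\dd t\le T(0)-3\lambda T(0)^2+3\int_0^\lambda\tau_t^{\star4}(\orig)\dd t .
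\]
Expanding the last term by \eqref{eq:taylor} yields
\begin{equation}\label{eq:T}
T(\lambda)\le T(0)-3\lambda T(0)^2+3b_4\lambda+p(\lambda)+R(\lambda).
\end{equation}
The map $x\mapsto x-3\lambda x^2$ increases on $[0,0.052]$, so $T(\lambda)\le0.052+0.0171\lambda+p(\lambda)+R(\lambda)$.

For $d=15$ and $\lambda=1.085$, the terms $n=5,\dots,10$ of $p$ are at most
\[
0.01486,\quad0.00755,\quad0.00415,\quad0.00244,\quad0.00153,\quad0.00100,
\]
and the remaining terms add up to at most $0.00266$. Thus $p(\Lambda)\le0.0342$ and $\int_0^\Lambda p\le0.0095$.

For $R$, note that $K(1/24)^{24}\le(24^{22}/23^{23})^{15/2}\le6.87\cdot10^{-8}$. By \eqref{eq:young}, \eqref{eq:g15} and \eqref{eq:S},
\[
5313\,\|\tau_t^{\star24}\|_\infty\le5313\,K(1/24)^{24}\Big(\frac{1.17}{\Lambda-t}\Big)^{20.4}\le0.009\,(\Lambda-t)^{-20.4}.
\]
Therefore $R(\Lambda)\le0.009\Lambda^{0.6}/0.6\le0.0158$ and $\int_0^\Lambda R\le0.009\Lambda^{1.6}/(21\cdot1.6)\le0.0004$. Altogether,
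\begin{align*}
T(\Lambda)&\le0.052+0.0186+0.0342+0.0158<0.121,\\
\int_0^\Lambda T(t)\dd t&\le0.0565+0.0101+0.0095+0.0004=0.0765 .
\end{align*}
By \eqref{eq:Z}, $Z(\Lambda)\le1.083$. This proves \eqref{eq:forbid}.

Now \eqref{eq:sup} gives $\triangle_\lambda\le1.085^2(0.052+0.0274+0.0342+0.0158)\le0.16$. For the other bound on $\triangle_\lambda$, use $b_3\le\beta$ and Proposition~\ref{prop:ball}(b) for $b_4$. Our bounds on the last three terms of \eqref{eq:sup} then add up to at most $0.085<\beta$ for $d=15$, and they decay faster than $\beta$ in $d$. Hence $\triangle_\lambda\le2\lambda^2\beta\le3\beta$.

Finally let $d\ge19$. Then $T(0)\le0.0268$ and $b_4\le0.00395$, and the same computations give $p(\lambda)\le0.0055\lambda^2$ and $R(\lambda)\le0.0002$. So \eqref{eq:T} becomes
\[
T(\lambda)\le0.027+0.0097\lambda+0.0055\lambda^2 .
\]
The integral of the right-hand side over $[0,1.085]$ is at most $0.0374$, whence $\lambda\le Z(\lambda)\le1.04$ by \eqref{eq:Z}. It follows that $T\le0.0431$ and $TZ^2\le0.0467<1-1/1.05$.
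\end{proof}

\subsection{The bootstrap argument for spread-out models}
Near dimension six we can afford only a small loss in the exponents. We achieve this by following several convolution powers at once.

\begin{prop}[The forbidden region for $d\ge7$]\label{prop:7}
Let $d\ge7$, $\varepsilon:=\|\varphi\|_\infty\le5\cdot10^{-6}$ and $\mu=1.0005$. Every $\lambda<\lambda_c$ is $\mu$-good and satisfies $\lambda\le\mu$ and $\triangle_\lambda\le71\varepsilon$.
\end{prop}

\begin{proof}
Assume that $Z(\Lambda)\le\mu$ and $T(\Lambda)\le4\cdot10^{-4}$, as is the case for small $\Lambda>0$. Then $\Lambda\le\mu$, and $\Lambda$ is $\mu$-good. For $8\le i\le16$ let $f_i(t)=K(1/12)\nm{\tau_t^{\star i}}{1/12}$.

We have $K(\theta)\le(\e\theta)^{7\theta/2}$ for $\theta\le1/3$. So \eqref{eq:young} gives
\[
\|\varphi^{\star n}\|_\infty\le\varepsilon(\e/n)^{7/2}\quad(n\ge3),\qquad
f_i(0)\le c_0\,i^{-7/24},\quad\text{where }c_0^{12}=\varepsilon(\e/12)^{7/2}.
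\]
By \eqref{eq:upper}, $f_i(t)\le f_i(0)+i\int_0^tf_{i+1}$ for $i\le15$. By \eqref{eq:young}, \eqref{eq:holder} and \eqref{eq:S},
\[
f_{16}(t)\le\frac{K(1/24)^2}{K(1/12)}\,S(t)^8f_8(t)\le0.8222\,\mu^8(\Lambda-t)^{-8}f_8(t)\le0.826\,(\Lambda-t)^{-8}f_8(t).
\]
We compare $f_i$ with
\[
g_i(t):=c_0\,\mu^{15}\,\frac{\Gamma(i-0.26)}{\Gamma(i)}\,(\Lambda-t)^{0.26-i}.
\]
These functions satisfy $g_i'=ig_{i+1}$. They also satisfy $g_{16}\ge0.826(\Lambda-t)^{-8}g_8$, because $\prod_{i=8}^{15}(1-0.26/i)>0.826$. By log-convexity of $\Gamma$, the ratio $\Gamma(i-0.26)/\Gamma(i)$ lies between $i^{-0.26}$ and $(i-1)^{-0.26}$. In particular $f_i(0)<g_i(0)$ for $8\le i\le15$. The integral inequalities exclude a first time at which one of these eight strict inequalities fails, so they persist on $[0,\Lambda)$. By \eqref{eq:young},
\[
\|\tau_t^{\star96}\|_\infty\le f_8(t)^{12}\le\varepsilon\,(\e/12)^{7/2}\mu^{180}\,7^{-3.12}(\Lambda-t)^{-92.88}.
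\]
Now \eqref{eq:taylor} with $m=96$ yields
\[
\frac{\|\tau_\Lambda^{\star3}\|_\infty}\varepsilon\le\frac{\e^{7/2}\mu^{92}}2\sum_{n=3}^{95}n^{-3/2}
+93\binom{95}2\Big(\frac\e{12}\Big)^{7/2}\frac{\mu^{181}\,7^{-3.12}}{0.12}\le22+48.5 .
\]
Hence $\triangle_\Lambda\le71\varepsilon$ and $T(\Lambda)\le3.6\cdot10^{-4}$, and \eqref{eq:Z} gives $Z(\Lambda)\le1.0004$. Both assumptions have been strictly improved, so by continuity they hold for all $\Lambda<\lambda_c$.
\end{proof}

\section{Bounds on the lace expansion}\label{sec:lace}
In this section $d\ge19$, so that $\beta\le0.0651$. We fix $\lambda<\lambda_c$ and $k\in\Rd$, and write
\[
\tau=\tlam,\qquad\omega(x)=1-\cos(k\cdot x),\qquad D=\int\omega\varphi=1-\widehat\varphi(k).
\]
By Proposition~\ref{prop:15}, $\lambda\le1.04$ and $\lambda$ is $1.05$-good.

\subsection{The expansion}
We recall results of \cite{HHLM} that hold for every connection function. By \cite[Section 3.3 and Proposition 3.8]{HHLM}, there are non-negative functions $\Pi^{(n)}$, $n\ge0$, such that for every $N\ge1$,
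\begin{equation}\label{eq:lace}
\tau=a_N+\lambda a_N\star\tau+R_N,\qquad a_N=\varphi+\sum_{n=0}^N(-1)^n\Pi^{(n)},\qquad|R_N|\le\lambda\Pi^{(N)}\star\tau .
\end{equation}
The proof of \cite[Proposition 4.5]{HHLM} shows that $\Pi^{(0)}\le\frac12\lambda^2(\varphi\star\tau)^2$. For $n\ge1$, \cite[Proposition 7.2]{HHLM} states that
\begin{equation}\label{eq:diag}
\Pi^{(n)}(x)\le\lambda^n\int\psi_0(w_0,u_0)\prod_{i=1}^{n-1}\psi(w_{i-1},u_{i-1};w_i,u_i)\;\psi_*(w_{n-1},u_{n-1};x)\dd\vec w\dd\vec u .
\end{equation}
Here, with $\tau^\circ=\delta+\lambda\tau$ and $\delta$ the Dirac mass at $\orig$,
\begin{align*}
\psi_0(w,u)&=\lambda\,\ut(w)\ut(u)\tau(u-w)+\delta(w)\big[\lambda(\ut\star\ut)(u)\tau(u)+\underline\varphi(u)\big],\\
\psi(a,b;w,u)&=\lambda^2\tau(u-w)\iint\ut(z-a)\ut(u-z)\ut^\circ(t-b)\ut(w-t)\tau(t-z)\dd t\dd z\\
&\quad+\lambda\,\ut^\circ(w-b)\iint\ut(z-a)\ut(u-z)\tau^\circ(t-w)\tau(t-z)\tau(t-u)\dd t\dd z\\
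&\quad+\ut^\circ(w-b)\ut(u-a)\tau(u-w),\\
\psi_*(a,b;x)&=\lambda\iint\ut(z-a)\ut(x-z)\ut^\circ(t-b)\ut(x-t)\tau(t-z)\dd t\dd z+\ut(x-a)\ut(x-b).
\end{align*}
The underlining does not change any value. Multiplying out all sums, including those in $\tau^\circ$, writes the right-hand side of \eqref{eq:diag} as a finite sum of \emph{diagrams of order $n$}. We call the underlined factors $\tau$ and $\varphi$ of a diagram its \emph{side lines}. In every diagram, the side lines form two chains from $\orig$ to $x$ that have no line in common.

\subsection{Bounds on a single line}

\begin{lemma}[Norms with and without displacement]\label{lem:line}
We have $\|\tau\|_{3/2}\le1.1$ and $\|\tau\|_3\le1.001$, as well as
\[
\|\sqrt\omega\,\varphi\|_{3/2}\le\sqrt D,\qquad\|\sqrt\omega\,\tau\|_{3/2}\le1.65\sqrt D .
\]
\end{lemma}

\begin{proof}
Let $r=\int_0^\lambda\tau_t^{\star2}\dd t$. By \eqref{eq:upper}, $\tau\le\varphi\cdot1+(1-\varphi)r$. Convexity gives
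\begin{equation}\label{eq:convex}
\tau^p\le\varphi+r^p\qquad(p\ge1),
\end{equation}
and \eqref{eq:taylor} gives
\begin{equation}\label{eq:r}
r\le\sum_{j=2}^{m-1}\lambda^{j-1}\varphi^{\star j}+(m-1)\int_0^\lambda(\lambda-t)^{m-2}\tau_t^{\star m}\dd t .
\end{equation}

\emph{Without displacement.} Put $\alpha_j=K(\frac1{3j})^j/K(\frac13)$, so that $\|f^{\star j}\|_{3/2}\le\alpha_j\nm f{1/(3j)}^j$. We take $m=10$ in \eqref{eq:r} and use \eqref{eq:g19}, \eqref{eq:S} and $\alpha_{10}\le0.00118$. This gives
\[
\|r\|_{3/2}\le\sum_{j=2}^91.04^{j-1}\alpha_j+9\alpha_{10}\cdot1.12\cdot1.05^{8.15}\,\frac{1.04^{0.85}}{0.85}\le0.261+0.022 .
\]
By \eqref{eq:convex}, $\|\tau\|_{3/2}^{3/2}\le1+0.283^{3/2}\le1.1^{3/2}$. Then \eqref{eq:young3} gives $\|r\|_3\le1.1^2\lambda\beta\le0.082$, and \eqref{eq:convex} gives $\|\tau\|_3\le1.001$.

\emph{With displacement.} For even, non-negative and integrable $f$, we have
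\[
\int\omega f^{\star j}=\widehat f(\orig)^j-\widehat f(k)^j\le j\,\|f\|_1^{j-1}\int\omega f .
\]
Thus $W(t)=\int\omega\tau_t$ satisfies $W'\le2SW\le2.1\,WS'/S$. Since $W(0)=D$, we get $W\le DS^{2.1}$.

Put $\gamma_j=\big(K(\frac2{3j})^j/K(\frac23)\big)^{1/2}$. By H\"older's inequality and \eqref{eq:young},
\[
\|\sqrt\omega\,\tau_t^{\star j}\|_{3/2}\le\Big(\int\omega\tau_t^{\star j}\Big)^{1/2}\|\tau_t^{\star j}\|_3^{1/2}
\le\sqrt{jD}\;S(t)^{(j+1.1)/2}\,\gamma_j\,\nm{\tau_t}{2/(3j)}^{j/2}.
\]
For $t=0$ this is at most $\sqrt{jD}\,\gamma_j$. For $j=20$ it is at most $1.12\sqrt{20D}\,\gamma_{20}S(t)^{18.7}$, by \eqref{eq:g19}. We take $m=20$ in \eqref{eq:r} and use \eqref{eq:S} and $\gamma_{20}\le3\cdot10^{-4}$. This gives
\[
\frac{\|\sqrt\omega\,r\|_{3/2}}{\sqrt D}\le\sum_{j=2}^{19}1.04^{j-1}\sqrt j\,\gamma_j
+19\sqrt{20}\,\gamma_{20}\cdot1.12\cdot1.05^{18.7}\,\frac{1.04^{0.3}}{0.3}\le0.836+0.240 .
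\]
Jensen's inequality gives $\int\omega^{3/4}\varphi\le D^{3/4}$, which proves the bound on $\sqrt\omega\,\varphi$. Together with \eqref{eq:convex}, it also gives
\[
\|\sqrt\omega\,\tau\|_{3/2}^{3/2}\le(1+1.076^{3/2})D^{3/4}\le1.65^{3/2}D^{3/4}.\qedhere
\]
\end{proof}

\subsection{Diagrammatic bounds}
We bound the diagrams using only the $L^{3/2}$ norms of their side lines. The number of side lines is recorded by a variable $s$. Let
\[
\ell(s)=0.075s+0.094s^2,\qquad\rho(s)=\ell(s)\big(1+\ell(s)+0.094s\big),
\]
and
\[
P_n(s)=s^3(1+0.165s)\big(1+\ell(s)\big)\rho(s)^{n-1}.
\]

\begin{lemma}[Diagrams with arbitrary side lines]\label{lem:ladder}
One can assign to each diagram $G$ a number $c(G)\ge0$ with the following properties.
\begin{enumerate}
\item[(a)] Replace each side line $\ut$ of $G$ by any even non-negative function of $L^{3/2}$ norm at most $1.1$, and $\underline\varphi$ by one of norm at most $1$. Then the integral of $G$ over $x$ is at most $1.04\cdot1.1^2\beta\,c(G)$.
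\item[(b)] If $m(G)$ is the number of side lines of $G$, then $\sum_Gc(G)s^{m(G)}=P_n(s)$, where the sum is over the diagrams of order $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $e$ for a function replacing $\ut$, possibly a different one at each occurrence, and $e^\circ=\delta+\lambda e$. Let $f_i(y)$ be the integral of $\lambda^i\psi_0\prod_{l=1}^i\psi$ over all variables, subject to $u_i-w_i=y$. Then $f_0$ is the sum of $\underline\varphi$ and two terms of the form $\lambda\tau\cdot(e\star e)$. Define
\[
\mathcal L_bf:=\lambda\,\tau(\cdot+b)\cdot(f\star e\star e^\circ),\qquad\mathcal L:=\mathcal L_\orig .
\]
Integrating against $\lambda\psi$ gives $f_i=\mathcal Lf_{i-1}+\mathcal L\mathcal Lf_{i-1}+\mathcal Kf_{i-1}$, where
\[
\mathcal Kf(y)=\lambda^2\iint(\mathcal L_{t-z}f)(y+z)\,\tau(t-z)\tau(t)e(z)\dd t\dd z .
\]
Indeed, the third term of $\psi$ produces $\mathcal L$. The first term, together with the $\delta$ part of $\tau^\circ(t-w)$ in the second, produces $\mathcal L\mathcal L$. The rest of the second term produces $\mathcal K$. In the same way, integrating against $\lambda\psi_*$ and over $x$ gives
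\begin{equation}\label{eq:end}
\lambda\big((f_{n-1}+\mathcal Lf_{n-1})\star e\star e\big)(\orig).
\end{equation}

We now estimate each term in $L^{3/2}$, by H\"older's inequality, \eqref{eq:young3} and Lemma~\ref{lem:line}. The two terms of $\mathcal L_bf$ add one and two side lines, respectively. Their norms are at most
\begin{align*}
\lambda\|\tau\|_3\|f\star e\|_3&\le1.04\cdot1.001\cdot1.1\,\beta\|f\|_{3/2}\le0.075\|f\|_{3/2},\\
\lambda^2\|\tau\|_{3/2}\|f\star e\star e\|_\infty&\le1.04^2\cdot1.1^3\beta\|f\|_{3/2}\le0.094\|f\|_{3/2}.
\end{align*}
So $\mathcal L_b$ contributes the factor $\ell(s)$, uniformly in $b$. By Minkowski's inequality and $\lambda^2(\tau\star\tau\star e)(\orig)\le0.094$, the operator $\mathcal K$ contributes $0.094s\,\ell(s)$. Each step from $f_{i-1}$ to $f_i$ thus contributes $\rho(s)$.

Since $\|\lambda\tau\cdot(e\star e)\|_{3/2}\le0.075\cdot1.1$, the function $f_0$ contributes $s+0.165s^2$. By \eqref{eq:young3}, the last step \eqref{eq:end} contributes $1.04\cdot1.1^2\beta\,s^2(1+\ell(s))$. Multiplying these factors proves the lemma.
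\end{proof}

To handle the displacement, we put one factor $\sqrt\omega$ on each of the two chains. Distributing a weight over both sides of a diagram is an idea used by Hara \cite{Har}.

\begin{prop}[Bounds on the lace-expansion coefficients]\label{prop:Pi}
We have
\[
\sum_{n\ge0}\int\Pi^{(n)}(x)\dd x\le3\beta,\qquad\sum_{n\text{ odd}}\int\omega(x)\Pi^{(n)}(x)\dd x\le13.2\,\beta D .
\]
\end{prop}

\begin{proof}
By \eqref{eq:young3}, $\int\Pi^{(0)}\le\frac12\lambda^2\|\varphi\star\tau\star\tau\|_\infty\le0.66\beta$. Since $P_1(1)\le1.362$ and $\rho(1)\le0.2135$, Lemma~\ref{lem:ladder} bounds the sum over $n\ge1$ by $2.2\beta$.

The function $\sqrt{\omega(x)}=\sqrt2\,|\sin(k\cdot x/2)|$ is subadditive. If the two chains of a diagram $G$ have increments $x_1,\dots,x_{m_1}$ and $y_1,\dots,y_{m_2}$, then
\[
\omega(x)\le\sum_{i=1}^{m_1}\sum_{j=1}^{m_2}\sqrt{\omega(x_i)}\sqrt{\omega(y_j)} .
\]
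There are $m_1m_2\le\lfloor m(G)^2/4\rfloor$ terms. In each of them, two different side lines are multiplied by $\sqrt\omega$. By Lemma~\ref{lem:line}, each of the two becomes $1.5\sqrt D$ times a function admissible in Lemma~\ref{lem:ladder}(a). Therefore
\[
\sum_{n\text{ odd}}\int\omega\,\Pi^{(n)}\le1.04\cdot1.65^2\,\beta D\sum_{m\ge3}\lfloor m^2/4\rfloor\,Q_m,
\qquad\text{where }\sum_mQ_ms^m=\frac{P_1(s)}{1-\rho(s)^2}.
\]
Applying $(s\,\mathrm d/\mathrm ds)^2$ at $s=1$ gives $\sum_mm^2Q_m\le19.61$. As $Q_3=1$ and $\lfloor9/4\rfloor=9/4-1/4$, the last sum in the bound is at most $18.61/4$. Finally, $1.04\cdot1.65^2\cdot18.61/4\le13.2$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\lambda<\lambda_c$, parts 1 and 3 are contained in Propositions~\ref{prop:15} and~\ref{prop:7}, which also show that $\lambda_c<\infty$. The function $\tlam(x)$ is the supremum of the connection probabilities inside bounded boxes, and these are continuous and non-decreasing in $\lambda$. Hence $\tlam\nearrow\tau_{\lambda_c}$ as $\lambda\nearrow\lambda_c$. Monotone convergence extends parts 1 and 3 to $\lambda_c$.

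Let $d\ge19$, $0<\lambda<\lambda_c$ and $k\ne\orig$. By Proposition~\ref{prop:Pi}, in \eqref{eq:lace} we have $R_N\to0$ and $a_N\to a$ in $L^1$, with $\|a-\varphi\|_1\le3\beta$. Taking Fourier transforms, we obtain
\[
\widehat\tau_\lambda\,(1-\lambda\widehat a)=\widehat a,\qquad\text{that is,}\qquad(1+\lambda\widehat\tau_\lambda)(1-\lambda\widehat a)=1 .
\]
In particular, $\widehat a$ is real and $1-\lambda\widehat a(\orig)=1/\chi(\lambda)>0$. The coefficients of even order are non-negative, so
\[
1-\lambda\widehat a(k)\ge\lambda\int\omega a\ge\lambda\Big(D-\sum_{n\text{ odd}}\int\omega\,\Pi^{(n)}\Big)\ge\lambda(1-13.2\beta)D .
\]
Since $13.2\beta\le0.86$ and $|\widehat\varphi|\le1$,
\[
\lambda|\widehat\tau_\lambda(k)|\le\frac{|\widehat\varphi(k)|+3\beta}{(1-13.2\beta)D}\le\frac{|\widehat\varphi(k)|+120\beta}D .
\]
By Lemma~\ref{lem:line} and monotone convergence, $\tlam\to\tau_{\lambda_c}$ in $L^{3/2}$. By the Hausdorff--Young inequality, the Fourier transforms converge in $L^3$. So the bound holds at $\lambda_c$ for almost every $k$.
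\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gamma}]
Propositions~\ref{prop:15} and~\ref{prop:7} give $\lambda_c\le1.083$ and show that every $\Lambda<\lambda_c$ is $1.17$-good. Letting $\Lambda\nearrow\lambda_c$ in \eqref{eq:S} gives $S(\lambda)\le1.17/(\lambda_c-\lambda)$. The bound $S(\lambda)\ge1/(\lambda_c-\lambda)$ holds for every connection function, by the proof of \cite[Theorem 1.3]{HHLM}. At $\lambda=0$ it gives $\lambda_c\ge1$. It remains to recall that $\chi=1+\lambda S$.
\end{proof}

\appendix
\section{Random walk properties}\label{sec:app}

\begin{proof}[Proof of Proposition~\ref{prop:ball}]
\emph{Reduction to the Boolean model.} Let $B$ be the centered ball of volume one, and let $r_d$ be its radius. The Brascamp--Lieb--Luttinger inequality \cite{BLL} gives $\|\varphi^{\star n}\|_\infty\le(\varphi^*)^{\star n}(\orig)$, where $\varphi^*$ is the symmetric decreasing rearrangement of $\varphi$. Since $0\le\varphi^*\le1$ and $\int\varphi^*=1$, we have $\int\varphi^*g\le\int_Bg$ for every symmetric decreasing $g$. Convolutions of symmetric decreasing functions are symmetric decreasing. We can therefore replace the factors $\varphi^*$ by $\mathbf 1_B$ one at a time, and may assume that $\varphi=\mathbf 1_B$ and $b_n=\varphi^{\star n}(\orig)$.

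\medskip
\emph{Part (a).} Let $X,X'$ be independent, with density proportional to $(1-t^2)^{(d-1)/2}$ on $[-1,1]$. The intersection of two balls consists of two caps, so $\varphi^{\star2}(x)=\mathbb P(2r_d|X|>|x|)$. Consequently,
\begin{equation}\label{eq:b34}
b_3=\mathbb E\big[\min\{1,2|X|\}^d\big],\qquad b_4=\mathbb E\big[\min\{2|X|,2|X'|\}^d\big].
\end{equation}
These integrals are classical in the theory of hard spheres \cite{LB}. The substitution $y=1-2t^2$ shows that $\mathbb E[(2|X|)^d;|X|\le\frac12]=\mathbb P(X\ge\frac12)$. Thus $b_3=\frac32\mathbb P(|X|>\frac12)$. This decreases in $d$, because the ratio of the densities in dimensions $d+1$ and $d$ decreases in $|t|$. For odd $d$, integration by parts gives
\[
\mathbb P\big(|X|>\tfrac12\big)=1-\frac12\sum_{i=0}^{(d-1)/2}\binom{2i}i\Big(\frac3{16}\Big)^i .
\]
Hence $b_3\le0.052$ for $d=15$ and $b_3\le0.0268$ for $d=19$.

\medskip
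\emph{Part (b).} Let $\nu=d/2\ge7.5$. With $s=r_d^2|k|^2/4$, we have $\widehat\varphi(k)=F(s)$, where
\[
F(s)=\Gamma(\nu+1)s^{-\nu/2}J_\nu(2\sqrt s)=\prod_{i\ge1}\Big(1-\frac s{s_i}\Big)
\]
and $2\sqrt{s_1}<2\sqrt{s_2}<\dots$ are the positive zeros of the Bessel function $J_\nu$ \cite[9.5.10]{AS}. By Fourier inversion,
\begin{equation}\label{eq:bn}
b_n=\frac{\nu}{\Gamma(\nu+1)^2}\int_0^\infty F(s)^ns^{\nu-1}\dd s,
\end{equation}
and this equals $1$ for $n=2$. We split the integral at $s_1$. We use the standard bounds
\begin{equation}\label{eq:digamma}
\log(x-0.5)\le\Gamma'(x)/\Gamma(x)\le\log(x-0.4)\qquad(x\ge1).
\end{equation}

Put $N=\nu+2$ and $M=(\nu+1)(\nu+2)$. The expansion $F(s)=1-s/(\nu+1)+s^2/(2M)-\dots$ shows that $\sum_is_i^{-l}=NM^{-l}$ for $l=1,2$. In particular $s_1\le M$. Jensen's inequality for the probability weights $(\nu+1)/s_i$ gives $\sum_is_i^{-l}\ge NM^{-l}$ for all $l\ge1$. Comparing the power series of the logarithms, we get $0\le F(s)\le(1-s/M)^N$ on $[0,s_1]$. So this interval contributes to \eqref{eq:bn} at most
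\[
\frac{M^\nu}{\Gamma(\nu+1)}\,\frac{\Gamma(nN+1)}{\Gamma(nN+\nu+1)}
\le\frac{(\nu+1)^\nu}{\Gamma(\nu+1)}\Big[\Big(n+\frac1{2N}\Big)\Big(n+1-\frac3{2N}\Big)\Big]^{-\nu/2}.
\]
Here we used \eqref{eq:digamma} and the concavity of the logarithm. For $n\ge4$, the square bracket is at least $n^2+\frac{17}{19}n\ge(n+0.42)^2$. By \eqref{eq:digamma}, $(\nu+1)^\nu\e^{-\nu}/\Gamma(\nu+1)$ decreases in $\nu$, and it is at most $0.3684$ at $\nu=7.5$. The contribution of $[0,s_1]$ is therefore at most $0.3684\,(\e/(n+0.42))^\nu$.

For the rest of the integral, we use $|J_\nu|\le1/\sqrt2$ for $\nu\ge1$ \cite[9.1.60]{AS}. We also use the bound $2\sqrt{s_1}>\nu+1.855\,\nu^{1/3}$ of Qu and Wong \cite{QW}, whose right-hand side exceeds $\nu+3.6$. Together they give
\[
\sup_{s\ge s_1}|F(s)|\le\delta_\nu:=\frac{\Gamma(\nu+1)}{\sqrt2}\Big(\frac2{\nu+3.6}\Big)^\nu .
\]
By the case $n=2$ of \eqref{eq:bn}, the interval $[s_1,\infty)$ contributes at most $\delta_\nu^{n-2}$. We have $\delta_{7.5}\le0.026$, and \eqref{eq:digamma} gives
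\[
\frac{\mathrm d}{\mathrm d\nu}\log\delta_\nu\le\log2-1+\frac{0.6}{\nu+3.6}\le-\frac14 .
\]
Since $\log(n+0.42)-1\le(n-2)/4$ for $n\ge4$, the product $\delta_\nu^{n-2}((n+0.42)/\e)^\nu$ decreases in $\nu$. At $\nu=7.5$, it is at most $0.026$ for $n=4$ and at most $0.0032$ for $n\ge5$. Adding the two contributions proves (b).

\medskip
\emph{Part (c).} For $d\ge16$, part (b) gives $b_4\le0.4\,(\e/4.42)^8\le0.0082$. For $d=15$, the density of $|X|$ is $\frac{6435}{2048}(1-t^2)^7$ on $[0,1]$. So \eqref{eq:b34} becomes the integral of a polynomial,
\[
b_4=2^{16}\Big(\frac{6435}{2048}\Big)^2\int_0^1t^{15}(1-t^2)^7\int_t^1(1-y^2)^7\dd y\dd t ,
\]
whose value is $0.00831$ to five decimal places.
\end{proof}

\end{document}
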